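\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\M{{\mathcal M}}
\def\ev{{\rm ev}}
\def\Int{{\rm Int}\,}

\begin{document}

\title[Hyperbolic pseudoconvex domains]
{Topology of hyperbolic pseudoconvex domains in almost complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Kobayashi hyperbolic, strictly pseudoconvex almost complex domain has tight boundary, and that it is a ball if its boundary is the standard contact sphere. No taming symplectic form is assumed. Such a structure on the ball is necessarily tamed in real dimension four, but not in higher dimension.
\end{abstract}

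\maketitle

\section*{Introduction}

The Kobayashi pseudodistance of an almost complex manifold was studied by B.~Kruglikov and M.~Overholt \cite{KO} and by S.~Kobayashi \cite{Ko}. It vanishes along every {\sl entire curve}, that is, every nonconstant pseudoholomorphic map defined on $\C$. S.~Ivashkovich and J.-P.~Rosay \cite[Theorem 1]{IR} proved that a relatively compact strictly pseudoconvex domain either is complete hyperbolic or contains an entire curve. Their theorem leaves open which domains can be hyperbolic, and which contact structures can occur on their boundaries. Pseudoconvexity alone does not restrict the boundary, since every closed contact manifold bounds a strictly pseudoconvex almost complex domain (see \cite[Section 1]{EM}).

The known restrictions require a symplectic form taming the structure. Overtwisted contact manifolds have no symplectic fillings \cite{Gr85,El90,Ni,BEM,SSZ}. By the theorem of Eliashberg, Floer and McDuff \cite{Mc91}, a symplectically aspherical filling of the standard sphere is a ball. This was extended to subcritical boundaries by A.~Oancea and C.~Viterbo \cite{OV} and by K.~Barth, H.~Geiges and K.~Zehmisch \cite{BGZ}. The existence theorems for entire curves in \cite{Ba,Ca,LYY} also concern tamed structures. Without taming, the closest earlier result is due to S.~Cattalani \cite{Ca}, following J.~Duval \cite{Du}: on a closed almost complex manifold with no null-homologous Ahlfors current, the moduli spaces of stable curves are compact. We know of no earlier restriction on the topology of a hyperbolic domain whose structure is not assumed to be tamed.

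In this paper we show that hyperbolicity can take the place of the symplectic form. Let $W$ be a hyperbolic strictly pseudoconvex almost complex domain of real dimension $2n\geq4$. Then no component of $\partial W$ is overtwisted (Theorem~\ref{tight}). If one component is the boundary of a subcritical Stein domain, then $W$ has the homology of that domain (Theorem~\ref{split}). If one component is the standard contact sphere, then $W$ is diffeomorphic to the ball (Theorem~\ref{ball}). In real dimension four, a domain bounded by a $3$-sphere is hyperbolic exactly when it is a ball and its structure is tamed. In every higher dimension the ball carries a hyperbolic structure which no symplectic form tames (Theorem~\ref{example}), so these results do not reduce to the symplectic ones. The conclusions about $W$ also hold when it contains no rational curve and no null-homologous Ahlfors current. In that form they include the case of symplectically aspherical fillings.

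In Section~2 we attach to $W$ an end which is ruled by spheres. In Section~3 we show that this family of spheres can degenerate only by producing an entire curve inside $W$. In Section~4 we deduce that it sweeps out the whole manifold. The use of such spheres goes back to Gromov \cite{Gr85} and to \cite{Mc91}; our normalization of them and the topological deductions follow \cite{BGZ}. The theorems are proved in Section~5.

\section{Preliminaries}

All manifolds and structures are $\mathcal C^\infty$, and contact structures are cooriented. On an almost complex manifold we set $d^c\rho=-d\rho\circ J$. A function $\rho$ is {\sl plurisubharmonic} if $dd^c\rho(v,Jv)\geq0$ for all $v$, and strictly so if the inequality is strict for $v\neq0$. A plurisubharmonic function is subharmonic along $J$-holomorphic curves. A $2$-form $\omega$ {\sl tames} $J$ if $\omega(v,Jv)>0$ for $v\neq0$. Areas and lengths are measured with multiplicity, in a Hermitian metric.

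\begin{definition}
A {\sl domain} is a compact connected almost complex manifold $(W,J)$ of real dimension $2n\geq4$ whose boundary is nonempty and strictly pseudoconvex. This means that $dd^c\rho(v,Jv)>0$ for all nonzero $v$ in $\xi=T\partial W\cap JT\partial W$, where $\rho$ is a defining function which is negative inside.
\end{definition}

The hyperplane field $\xi$ is then a contact structure, cooriented by $d^c\rho$. We call $W$ {\sl hyperbolic} if it contains no entire curve. By \cite{IR} this is equivalent to the complete Kobayashi hyperbolicity of its interior.

\begin{definition}
An {\sl Ahlfors current} in $W$ is a weak limit of currents $[G_k]/{\rm area}(G_k)$, where each $G_k$ is a finite union of closed $J$-holomorphic discs in $W$ and ${\rm length}(\partial G_k)/{\rm area}(G_k)\to0$. It is {\sl null-homologous} if it vanishes on all closed $2$-forms on $W$. The domain satisfies {\sl condition} {\rm(A)} if it contains neither a nonconstant $J$-holomorphic sphere nor a null-homologous Ahlfors current.
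\end{definition}

A taming form is positive on every Ahlfors current. Hence (A) holds when $J$ is tamed by a symplectic form vanishing on $\pi_2(W)$.

We will use Ahlfors' length-area argument in the following form.

\begin{lemma}\label{ahl}
Let $\lambda$ be a $1$-form and let $f$ be a $J$-holomorphic map defined on $\C$. Suppose that $\lambda(v)^2\leq C\,d\lambda(v,Jv)$ for all vectors $v$ at points of $f(\C)$. Then $f^*d\lambda=0$.
\end{lemma}

\begin{proof}
The form $f^*d\lambda$ is nonnegative. Let $I(r)$ be its integral over $\{|\zeta|<r\}$. Stokes' formula and the Cauchy--Schwarz inequality give $I(r)^2\leq2\pi Cr\,I'(r)$. If $I(r_0)>0$, integration gives $1/I(r_0)\geq(2\pi C)^{-1}\log(r/r_0)$ for all $r>r_0$, which is impossible.
\end{proof}

Let $(Y,\xi=\ker\alpha)$ be a closed contact manifold and let $s$ be the coordinate on an interval $I$. We call a structure $J$ on $Y\times I$ {\sl convex} if $J\xi=\xi$, if $d\alpha$ tames $J|_\xi$, and if $d^cs$ restricts to a positive multiple of $\alpha$ on each level of $s$. We call it {\sl cylindrical} if moreover it is independent of $s$ and $J\partial_s$ is the Reeb field of $\alpha$. In the cylindrical case $d^cs=\alpha$, and $h(s)$ is strictly plurisubharmonic wherever $h'>0$ and $h''>0$.

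\begin{lemma}\label{collar}
\begin{itemize}
\item[]
\item[(i)] Near a compact strictly pseudoconvex hypersurface there are product coordinates in which $J$ is convex and $s$ is a given defining function.
\item[(ii)] Convex structures given near the two ends of $Y\times[0,1]$ extend, after shrinking their domains, to a convex structure on $Y\times[0,1]$.
\item[(iii)] If $J$ is convex and $I$ is compact, there are $\kappa,c>0$ such that $dd^ch(s)(v,Jv)\geq c\,h'(s)|v|^2$ wherever $h'\geq0$ and $h''\geq\kappa h'$.
\end{itemize}
\end{lemma}

\begin{proof}
Nearby levels of a defining function are strictly pseudoconvex, so (i) follows from Gray's stability theorem.

At a point, a convex structure is given by a tamed complex structure on $\xi$, a complex structure inducing a fixed orientation on the plane $T(Y\times I)/\xi$, and an off-diagonal block which ranges over a vector space. These data form a contractible space, which proves (ii).

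Finally, $dd^ch(s)=h'dd^cs+h''ds\wedge d^cs$. The quadratic form $(ds\wedge d^cs)(v,Jv)=ds(v)^2+ds(Jv)^2$ vanishes exactly on $\xi$, where $dd^cs(v,Jv)$ is positive definite. So $dd^cs+\kappa\,ds\wedge d^cs$ tames $J$ for large $\kappa$, and (iii) follows.
\end{proof}

\section{Extension of a domain by a ruled end}

\subsection{Split contact manifolds}
Let $V$ be a connected Stein manifold of complex dimension $n-1$. We assume that $V$ has a strictly plurisubharmonic Morse exhaustion $\psi\geq0$ with finitely many critical points. If $n=2$ we take $V$ to be the complement of a finite subset of $\C$. Fix $a$ larger than all critical values of $\psi$. On $V\times\C$, with coordinate $w$ on the second factor, set
$$
\varphi=\psi+\log(1+|w|^2),\qquad \Omega=\{\varphi\leq a\},\qquad \Sigma=\partial\Omega,\qquad Z=\{\varphi\geq a\}.
$$
We call the contact manifold $\Sigma$ {\sl split}. Up to contactomorphism these are the boundaries of the subcritical Stein domains \cite[Chapter 14]{CE}. The choice $V=\C^{n-1}$, $\psi=|\cdot|^2$, with $a$ small, gives a strictly convex $\Omega$, so that $\Sigma$ is the standard contact sphere.

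The critical points of $\psi$ and $\varphi$ have index at most $n-1$. This has the following consequences.
\begin{itemize}
\item[(S1)] $H_k(V;\Z)=0$ for $k\geq n$, and $H_{n-1}(V;\Z)$ is free.
\item[(S2)] Up to homotopy, $\Omega\simeq V$ is obtained from $\Sigma$ by attaching cells of dimension at least $n+1$.
\item[(S3)] Every class in $H_1(V;\Z)$ is represented by loops lying outside any given compact set.
\end{itemize}
For $n\geq3$, property (S3) holds because a generic loop misses the stable manifolds of the critical points of $\psi$. For $n=2$ it holds because $V$ is planar.

\subsection{Extension of the almost complex structure}
Recall that a {\sl Liouville cobordism} is a compact connected manifold $E$ with a $1$-form $\mu$ such that $d\mu$ is symplectic and the Liouville field is transverse to $\partial E$. This field points inwards along the negative boundary and outwards along the positive boundary. In Sections~2--4 we fix the following data:
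\begin{itemize}
\item a domain $(W,J)$ and a component $Y$ of $\partial W$;
\item a Liouville cobordism $(E,\mu)$ with negative boundary $Y$ and positive boundary $\Sigma\sqcup Y'$, where $\Sigma$ is split and $Y'$ may be empty.
\end{itemize}
Choose a collar $Y\times[-1,0]$ of $Y$ in $W$ on which $J$ is convex. For $-1\leq t\leq0$ set $W^t=W\setminus(Y\times(t,0])$. Let
$$
X=W\cup(Y\times[0,1])\cup E\cup(\Sigma\times[0,1])\cup Z,\qquad b=a+1.
$$
Thus $\partial X=(\partial W\setminus Y)\sqcup Y'$.

\begin{proposition}\label{ext}
The structure $J$ extends to $X$ so that it is the product complex structure on $Z$ and $\partial X$ is strictly pseudoconvex. Moreover there is a $1$-form $\lambda$ on $X$ such that:
\begin{itemize}
\item[(i)] $\lambda=0$ on $W^{-1}$, and $d\lambda$ tames $J$ on $X\setminus W^{-1}$;
\item[(ii)] on each compact subset of $X$ we have $\lambda(v)^2\leq C\,d\lambda(v,Jv)$ for some $C$;
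\item[(iii)] $\lambda=h'(s)\,d^cs$ on $Y\times(-1,0]$, where $h'>0$;
\item[(iv)] $\lambda$ is a positive constant multiple of $d^c\varphi$ on $\{\varphi\geq b\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Near each component of $\partial E$ the Liouville flow gives coordinates in which $\mu=e^s\alpha$. Choose $J$ on $E$ tamed by $d\mu$ and cylindrical in these coordinates, so that $\mu=d^c(e^s)$ near $\partial E$. By Lemma~\ref{collar} we can join it, through convex structures on the two collars, to the given structures on $W$ and on $Z$.

Along the first junction the coordinate $s$ runs over $[-1,1+\varepsilon]$, and $J$ is cylindrical for $s\geq1$. Let $\kappa$ be given by Lemma~\ref{collar}(iii). Define $h$ by $h(-1)=0$ and
$$
h'(s)=\exp\big(\kappa s-(s+1)^{-1}\big)\quad\text{for }-1<s\leq1.
$$
Continue it with $h''>0$ on $[1,1+\varepsilon]$, so that $h'=Me^s$ near $1+\varepsilon$ for some large constant $M$. Then $h(s)$ is strictly plurisubharmonic for $s>-1$. Set $\lambda=0$ on $W^{-1}$, $\lambda=d^ch(s)$ along this junction, and $\lambda=M\mu$ on the adjacent part of $E$.

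Along the second junction $s$ runs over $[-\varepsilon,\infty)$. Here $J$ is cylindrical for $s\leq0$, and $s=\varphi-a+1$ on $Z$. Let $\kappa_1$ be the constant of Lemma~\ref{collar}(iii) for $\Sigma\times[0,1]$. Choose an increasing function $h_1$ such that:
\begin{itemize}
\item $h_1'=Me^s$ near $-\varepsilon$, and $h_1''>0$ on $[-\varepsilon,0]$;
\item $h_1''\geq\kappa_1h_1'$ on $[0,1]$;
\item $h_1''\geq0$ on $[1,\infty)$, and $h_1'$ is constant on $[2,\infty)$.
\end{itemize}
Then $h_1(s)$ is strictly plurisubharmonic, and we set $\lambda=d^ch_1(s)$ there. This gives (i), (iii) and (iv).

It suffices to check (ii) near $s=-1$. There $\lambda(v)^2\leq C\,h'(s)^2|v|^2$, whereas $d\lambda(v,Jv)\geq c\,h'(s)|v|^2$ by Lemma~\ref{collar}(iii).
\end{proof}

Let $\PP^1=\C\cup\{\infty\}$ and $\bar X=X\cup(V\times\{\infty\})$. By (iv), $d\lambda$ extends to a smooth closed form $\Theta$ on $\bar X$. It vanishes on $W^{-1}$ and tames $J$ elsewhere.

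We will perturb $J$ slightly on the shell $O=\{a<\varphi<b\}$. This leaves $W$ untouched and preserves (i)--(iv). Set
$$
R=e^{b/2},\qquad D=\{|w|>R\}\cup\{\infty\},\qquad K=\bar X\setminus(\{\psi>b\}\times\PP^1).
$$
The set $K$ is compact. The structure remains the product structure on the open sets $V\times D$ and $\{\psi>b\}\times\PP^1$. For $c\in D$, the complex hypersurface $V\times\{c\}$ is closed in $\bar X$.

\section{Compactness of the family of spheres}

\subsection{The family of spheres}
For $\psi(v)\geq b$ let $u_v(\zeta)=(v,\zeta)$. Fix $v_0$ with $\psi(v_0)>b$, and let $A\in H_2(\bar X;\Z)$ be the class of $u_{v_0}$. Then $c_1(A)=2$, and $A$ has intersection number one with $V\times\{c\}$ for every $c\in D$.

\begin{lemma}\label{spheres}
Let $u:\PP^1\to\bar X$ be a $J$-holomorphic sphere in the class $A$.
\begin{itemize}
\item[(i)] The function $w\circ u$ maps $u^{-1}(V\times D)$ biholomorphically onto $D$.
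\item[(ii)] The sphere avoids a neighborhood of $\partial X$ which does not depend on $u$.
\item[(iii)] Either $u(\PP^1)\subset K$, or $u$ is a reparametrization of some $u_v$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $w\circ u$ equals a constant $c$ on a component of $u^{-1}(V\times D)$. That component is then open and closed in $\PP^1$, so $u$ takes values in the Stein manifold $V\times\{c\}$ and is constant. This is absurd. Hence $u$ meets each $V\times\{c\}$ in isolated points of positive multiplicity. The multiplicities add up to one, which proves (i).

By Lemma~\ref{collar} there is a plurisubharmonic function which is positive on $\partial X$ and supported in a thin collar of $\partial X$. It is constant along $u$, and it vanishes where $u$ meets $V\times\{\infty\}$. This proves (ii).

Let $\chi$ be convex, zero on $(-\infty,b]$ and positive on $(b,\infty)$. Extended by zero, $\chi\circ\psi$ is plurisubharmonic on $\bar X$, hence constant along $u$. If the constant is zero, then $u(\PP^1)\subset K$. Otherwise $u$ is a holomorphic sphere in $V\times\PP^1$. Its first component is constant, and its second has degree one by (i).
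\end{proof}

Fix distinct points $c_1,c_2,c_3\in D$ with $c_3=\infty$. Let $\M$ be the space of $J$-holomorphic spheres $u$ in the class $A$ such that $u(c_j)\in V\times\{c_j\}$ for $j=1,2,3$. By Lemma~\ref{spheres}(i), each sphere in the class $A$ has exactly one reparametrization in $\M$. Let $\M_0$ be the set of $u\in\M$ with image in $K$. The other elements of $\M$ are of the form $u_v$.

\begin{lemma}\label{regular}
After a generic small perturbation of $J$ on $O$, the space $\M$ is an oriented manifold of dimension $2n-2$.
\end{lemma}

\begin{proof}
We use the standard transversality theorem \cite[Theorem 3.1.6 and Remark 3.2.3]{MS}. It states that, after a generic perturbation of $J$ on a relatively compact open set, every simple sphere meeting that set is regular. Regular spheres in the class $A$ form an oriented manifold of dimension $2n+2c_1(A)$. The proof uses no symplectic form outside the set where $J$ is perturbed.

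All spheres in the class $A$ are simple, by Lemma~\ref{spheres}(i). A sphere which misses $O$ lies in $\{\varphi\geq b\}\cup(V\times\{\infty\})$, so it is a reparametrization of some $u_v$. It is regular because its pulled-back tangent bundle is $\mathcal O^{n-1}\oplus\mathcal O(2)$. So the spheres in the class $A$ form an oriented manifold of dimension $2n+4$. They meet the hypersurfaces $V\times\{c_j\}$ transversally. Hence $\M$ is a slice for the free action of $PSL_2(\C)$ on this manifold.
\end{proof}

We fix such a perturbation from now on.

\subsection{Entire curves and Ahlfors currents}
The form $\Theta$ vanishes on $W^{-1}$, so it gives no bound on the area of the spheres there. The next statement describes what happens when compactness fails.

\begin{proposition}\label{compact}
Suppose that $\M_0$ is not compact in the $\mathcal C^\infty$ topology. Then $W$ is not hyperbolic. If moreover $H_2(W;\R)\to H_2(X;\R)$ is injective, then $W$ does not satisfy {\rm(A)}.
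\end{proposition}

\begin{proof}
{\bf Step 1. A bound near infinity.} For $u\in\M_0$ let $g:D\to\PP^1$ be the inverse of $w\circ u$. It is univalent and fixes $c_1,c_2,\infty$. By Koebe's theorem, such maps form a compact family of univalent maps. We have $u\circ g(w)=(F(w),w)$, where $F$ is holomorphic on $D$ with values in the compact set $\{\psi\leq b\}$. Let $D'=\{|w|>2R\}\cup\{\infty\}$. By the Cauchy estimates, $|du|$ is bounded on $u^{-1}(V\times D')$, uniformly in $u\in\M_0$.

\smallskip
\noindent{\bf Step 2. An entire curve in $W$.} By elliptic regularity, a uniform bound on $|du|$ would make $\M_0$ compact. So there are $u_k\in\M_0$ with $\max|du_k|\to\infty$. Rescaling at points of maximum, and passing to a subsequence, we obtain a nonconstant $J$-holomorphic map $f:\C\to K$.

Observe that if $df=0$ on $f^{-1}(U)$ for an open set $U$, then $f$ avoids $U$. Indeed, the preimage of a point of $U$ is open and closed in $\C$.

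By Step~1 this applies to $U=V\times D'$. So $f$ takes values in a compact subset of $X$. Proposition~\ref{ext}(ii) and Lemma~\ref{ahl} now give $f^*\Theta=0$. The observation then applies to $U=X\setminus W^{-1}$, where $\Theta$ tames $J$. Thus $f(\C)\subset W$, and $W$ is not hyperbolic.

If the areas of the $u_k$ are bounded along a subsequence, then $f$ has finite area. By the removal of singularities, which holds for any Hermitian metric \cite[Chapter III]{Hu}, it extends to a nonconstant sphere in $W$, and (A) fails. We may therefore assume that ${\rm area}(u_k)\to\infty$.

\smallskip
\noindent{\bf Step 3. Discs with short boundary.} The integral of $u_k^*\Theta$ depends only on $A$. The form $\Theta$ is nonnegative on all complex lines, and it tames $J$ on the closure of $K\setminus W^{-1/2}$, which is compact. Hence the area of the part of $u_k$ outside $W^{-1/2}$ is bounded. By the coarea formula and Sard's theorem, there are regular values $t_k\in(-1/2,0)$ of $s\circ u_k$ on the collar of $Y$ for which the curves $u_k|_{\{s\circ u_k=t_k\}}$ have bounded length.

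Let $G_k=u_k^{-1}(W^{t_k})$. We claim that $\PP^1\setminus G_k$ is connected. Suppose that $U$ is a component of this set which does not contain $\infty$. Then $u_k(\bar U)\subset X$ by Lemma~\ref{spheres}(i). Let $\nu$ be the outer normal of $U$. Near $\partial U$ we have $s\circ u_k>t_k$ on the side of $U$. So Stokes' formula and Proposition~\ref{ext}(iii) give
$$
0\leq\int_Uu_k^*\Theta=\int_{\partial U}u_k^*\lambda=h'(t_k)\int_{\partial U}\partial_\nu(s\circ u_k)<0 .
$$
This contradiction proves the claim. (The computation is the integrated maximum principle of \cite[Lemma 7.2]{AS}.)

It follows that $G_k$ is a finite union of closed discs. The area of $u_k|_{G_k}$ tends to infinity and its boundary length is bounded. A subsequence of the normalized currents therefore converges to an Ahlfors current $T$ in $W$.

\smallskip
\noindent{\bf Step 4. The class of $T$.} Let $\eta$ be a closed $2$-form on $\bar X$. The integral of $u_k^*\eta$ over $\PP^1$ does not depend on $k$, and its integral over $\PP^1\setminus G_k$ is bounded. Hence $T(\eta)=0$, that is, $[T]=0$ in $H_2(\bar X;\R)$.

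By the Thom isomorphism for $V\times\{\infty\}$, the kernel of $H_2(X;\R)\to H_2(\bar X;\R)$ is spanned by the tori $\gamma\times\{|w|=2R\}$, where $\gamma$ is a loop in $V$. By (S3) we may take $\gamma$ in $\{\psi>b\}$. The torus then bounds $\gamma\times\{|w|\leq2R\}$ in $X$. So this kernel is zero, and $[T]=0$ in $H_2(X;\R)$. If $H_2(W;\R)\to H_2(X;\R)$ is injective, then $T$ is null-homologous in $W$ and (A) fails.
\end{proof}

\section{Evaluation map associated with the family}

In this section we assume that $\M_0$ is compact. We write $\ev(u,\zeta)=u(\zeta)$.

\subsection{Degree of the evaluation map}

\begin{proposition}\label{degree}
The manifold $X$ has no boundary. The inclusion $V\times\{c_1\}\to X$ induces surjections on the fundamental group and on integral homology.
\end{proposition}

\begin{proof}
By Lemma~\ref{spheres}, $\ev$ maps $\M\times\C$ into $\Int X$. This map is proper. Indeed, a sphere meeting a given compact set $L\subset X$ belongs to $\M_0$, or equals $u_v$ with $v$ in a compact set. These spheres form a compact subset of $\M$. On this subset $u(\zeta)$ leaves $L$ uniformly as $\zeta\to\infty$.

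The point $p=(v_0,0)$ has the single preimage $(u_{v_0},0)$, and $\ev$ is a local diffeomorphism there. Since $\Int X$ is connected, $\ev$ has degree $\pm1$. In particular it is onto $\Int X$. By Lemma~\ref{spheres}(ii), this forces $\partial X=\emptyset$.

A proper map of degree $\pm1$ between oriented manifolds is onto in homology, by Poincar\'e duality with compact supports. The maps $(u,\zeta)\mapsto u((1-t)\zeta+tc_1)$ form a homotopy in $X$ from $\ev$ to a map with values in $V\times\{c_1\}$. This proves the assertion on homology.

The same homotopy shows that $\ev$ lifts to the connected covering $X'\to X$ which corresponds to the image of $\pi_1(V\times\{c_1\})$. The lift is proper, so it has a degree. Computed at one point of the fiber over $p$, this degree is $\pm1$. Computed at any other point of that fiber, it would be zero. Hence the covering has one sheet.
\end{proof}

\subsection{Foliation in real dimension four}

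\begin{proposition}\label{four}
If $n=2$, the structure $J$ on $W$ is tamed by a symplectic form.
\end{proposition}

\begin{proof}
We have $A\cdot A=0$ and $c_1(A)=2$. The adjunction formula and positivity of intersections hold in every almost complex $4$-manifold \cite[Appendix E]{MS}. They show that the spheres of $\M$ are embedded and pairwise disjoint. So $\ev:\M\times\PP^1\to\bar X$ is injective. It is proper and its image contains $X$, so it is bijective.

The plane $T_u\M$ is the kernel of a real-linear Cauchy--Riemann operator on the normal bundle of $u$, which has degree zero. By the similarity principle, the zeros of a nonzero element of this kernel are isolated and positive, so there are none \cite{HLS}. Hence $\ev$ is a diffeomorphism.

Write $\ev^{-1}=(\pi,q)$. The fibers of $\pi$ are $J$-holomorphic. Orient the surface $\M$ by the complex orientation of their normal bundles, and let $\sigma$ and $\tau$ be positive area forms on $\M$ and $\PP^1$. Then $\pi^*\sigma(v,Jv)\geq0$, with equality only if $v$ is tangent to a fiber. For such $v\neq0$ we have $q^*\tau(v,Jv)>0$. As in Thurston's construction, the closed form $N\pi^*\sigma+q^*\tau$ therefore tames $J$ on the compact set $W$ when $N$ is large. A closed taming form is symplectic.
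\end{proof}

\section{Topology of hyperbolic domains}

\subsection{Tightness of the boundary}
We use overtwistedness in the sense of \cite{El89,BEM}, and we need two existence theorems.
\begin{itemize}
\item Every almost contact structure on a closed manifold of dimension at least three is homotopic to an overtwisted contact structure \cite{El89,BEM}.
\item Let $E$ be a connected almost symplectic cobordism of dimension $2n\geq4$ between nonempty contact manifolds. Assume that a component of its negative boundary is overtwisted. If $n=2$, assume also that a component of its positive boundary is overtwisted. Then $E$ is a Liouville cobordism between the same contact manifolds (Eliashberg and Murphy \cite[Theorem 1.1]{EM}).
\end{itemize}

\begin{theorem}\label{tight}
Let $W$ be a domain which is hyperbolic or satisfies {\rm(A)}. Then no component of $\partial W$ is overtwisted.
\end{theorem}

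\begin{proof}
Suppose that a component $Y$ is overtwisted. Let $E$ be $Y\times[0,1]$ with a small open ball removed from its interior, and let $\Sigma$ be the boundary of that ball. Declare $Y\times\{0\}$ negative, with its given contact structure. Declare $\Sigma$ positive, with the standard contact structure inducing its boundary orientation.

Choose cylindrical almost complex structures near these two components. They extend along a straight arc joining the components. The manifold $E$ is the union of a regular neighborhood of $(Y\times\{0\})\cup{\rm arc}\cup\Sigma$ and a collar of $Y'=Y\times\{1\}$. So they extend to all of $E$. After a homotopy near $Y'$, the extension is cylindrical over an overtwisted contact structure on $Y'$. Thus $E$ is an almost symplectic cobordism from $Y$ to $\Sigma\sqcup Y'$. By the theorem of Eliashberg and Murphy it is a Liouville cobordism.

Form $X$ as in Section~2, with $V=\C^{n-1}$. It has the homotopy type of $W$ with an interior point removed. Hence $H_2(W;\R)\to H_2(X;\R)$ is an isomorphism, and $\M_0$ is compact by Proposition~\ref{compact}. Proposition~\ref{degree} gives $\partial X=\emptyset$. This is a contradiction, since $Y'\subset\partial X$.
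\end{proof}

\subsection{Domains with split boundary}

\begin{theorem}\label{split}
Let $W$ be a domain which is hyperbolic or satisfies {\rm(A)}. Suppose that a component of $\partial W$ is contactomorphic to a split manifold $\Sigma=\partial\Omega$, with $\Omega\subset V\times\C$. Then:
\begin{itemize}
\item[(a)] $\partial W$ is connected, the map $\pi_1(\partial W)\to\pi_1(W)$ is onto, and $H_*(W;\Z)\cong H_*(\Omega;\Z)$;
\item[(b)] if $n\geq3$ and $\Omega$ is simply connected, then $W$ is diffeomorphic to $\Omega$;
\item[(c)] if $n=2$, then $J$ is tamed by a symplectic form.
\end{itemize}
\end{theorem}

\begin{proof}
Take for $E$ a compact piece of the symplectization of $\Sigma$. Then $X$ is $W$ with a half-infinite collar attached, and $\M_0$ is compact by Proposition~\ref{compact}. Proposition~\ref{four} gives (c).

By Proposition~\ref{degree}, $\partial W=\Sigma$ and $V\times\{c_1\}\to X$ is onto on $\pi_1$ and on homology. This inclusion factors through $Z\simeq\Sigma$, which proves the assertion on $\pi_1$. By (S1) we also get $H_k(W;\Z)=0$ for $k\geq n$.

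Let $k\leq n-1$. By (S2), the map $H_k(V)\to H_k(Z)=H_k(\Sigma)$ is an isomorphism. The kernel of $H_k(\Sigma)\to H_k(W)$ is the image of
$$
H_{k+1}(W,\Sigma)\cong H^{2n-k-1}(W).
$$
This group is zero for $k\leq n-2$. For $k=n-1$ it is the finite group ${\rm Ext}(H_{n-1}(W),\Z)$, whereas $H_{n-1}(\Sigma)$ is free. So $V\times\{c_1\}\to X$ is a homology isomorphism, and (a) is proved.

For (b), let $\Omega_1\subset Z$ be the image of $\Omega$ under a large translation of the coordinate $w$. Let $W_1=X\setminus\{\varphi>b'\}$, with $b'$ so large that $\Omega_1\subset\Int W_1$. Then $W_1$ is diffeomorphic to $W$ and simply connected, and $\Omega_1\to W_1$ is a homology isomorphism. The cobordism $W_1\setminus\Int\Omega_1$ has both ends diffeomorphic to $\Sigma$, which is simply connected by (S2). It is itself simply connected by van Kampen's theorem, and its homology relative to $\partial\Omega_1$ vanishes by excision. Since $2n\geq6$, Smale's $h$-cobordism theorem shows that it is a product. Hence $W$ is diffeomorphic to $\Omega$.
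\end{proof}

\subsection{Characterization of the ball}

\begin{theorem}\label{ball}
Let $W$ be a domain of real dimension $2n$.
\begin{itemize}
\item[(a)] Suppose that $W$ is hyperbolic or satisfies {\rm(A)}, and that a component of $\partial W$ is contactomorphic to the standard sphere. Then $W$ is diffeomorphic to the closed ball.
\item[(b)] Suppose that $n=2$ and that a component of $\partial W$ is diffeomorphic to $S^3$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $W$ is hyperbolic;
\item[(ii)] $W$ satisfies {\rm(A)};
\item[(iii)] $W$ is diffeomorphic to the closed ball and $J$ is tamed by a symplectic form.
\end{itemize}
\end{itemize}
\end{theorem}

\begin{proof}
For $n\geq3$, assertion (a) is Theorem~\ref{split}(b) with $V=\C^{n-1}$. For $n=2$, Theorem~\ref{split} shows that $H_2(W)=0$, that $\partial W$ is connected, and that $J$ is tamed by a symplectic form $\omega$. Then $(W,\omega)$ is a weak symplectic filling of the standard $S^3$. Every such filling is diffeomorphic to a blow-up of the ball \cite{Gr85,El90,Mc90}. Since $H_2(W)=0$, it is the ball.

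We turn to (b). Assume (i) or (ii). The contact structure on $S^3$ is tight by Theorem~\ref{tight}, hence standard by \cite{El92}. So (iii) follows from (a) and Theorem~\ref{split}(c). Conversely, under (iii) the taming form is exact. Then (ii) is clear, and (i) follows from Lemma~\ref{ahl}.
\end{proof}

Applying (a) to the region bounded by a large sphere gives a converse of Liouville's theorem.

\begin{corollary}
Let $N$ be a closed connected $2n$-manifold, $n\geq2$, which is not homeomorphic to a sphere. Every almost complex structure on $\C^n\#N$ which is standard outside a compact set has an entire curve with relatively compact image.
\end{corollary}

Such structures exist in abundance. Since $\pi_5(SO(6)/U(3))=0$, they exist for every closed almost complex $6$-manifold $N$, for instance for $N=S^3\times S^3$.

\subsection{Hyperbolic structures which are not tamed}
The equivalence in Theorem~\ref{ball}(b) is special to real dimension four.

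\begin{theorem}\label{example}
Let $n\geq3$ and $g\geq2$. The closed unit ball of $\C^n$ carries a hyperbolic almost complex structure $J$ which is standard near the boundary and has an embedded closed $J$-holomorphic curve of genus $g$. No symplectic form tames $J$.
\end{theorem}

\begin{proof}
Let $J_0$ and $\omega_0$ be the standard complex structure and symplectic form. Let $S\subset\R^3\subset\C^n$ be a closed surface of genus $g$ in the open unit ball, and let $j$ be the rotation by a right angle in $TS$.

\smallskip
\noindent{\bf Step 1. The structure.} Along $S$ write $T\C^n=TS\oplus iTS\oplus F$, where $F$ is the orthogonal complement of $TS\oplus iTS$. For $p,q\in TS$ and $e\in F$ set
$$
J(p+iq+e)=jp-q-i\,jq+ie .
$$
A direct computation gives $J^2=-I$ and $\omega_0(x,Jx)=|q|^2+|e|^2$ for $x=p+iq+e$. In particular $J+J_0$ is invertible.

To extend $J$ we use S\'evennec's transform $P=(J+J_0)^{-1}(J-J_0)$; see \cite{Au}. The operator $P$ anticommutes with $J_0$, the operator $I-P$ is invertible, and
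\begin{equation}\label{cayley}
J=J_0(I+P)(I-P)^{-1},\qquad \omega_0(x,Jx)=|y|^2-|Py|^2\quad\text{for }x=(I-P)y .
\end{equation}
Thus $\|P\|\leq1$ along $S$. Extend $P$ to a tubular neighborhood of $S$ by the normal projection. Multiply it by a cut-off function with values in $[0,1]$ which equals $1$ exactly on $S$. Then $\|P\|<1$ off $S$, and \eqref{cayley} defines an almost complex structure $J$ on the ball, equal to $J_0$ near the boundary.

We have $\omega_0(x,Jx)\geq0$, with equality for $x\neq0$ exactly when $x\in TS$. The surface $S$ is $J$-holomorphic and null-homologous, so no closed form tames $J$.

\smallskip
\noindent{\bf Step 2. A curvature inequality.} A Hermitian metric for $J$ has a unique Hermitian connection $\nabla$ whose torsion has no $(1,1)$-part. Its $(0,1)$-part is given by $\nabla_{\bar Z_1}Z_2=[\bar Z_1,Z_2]^{1,0}$ and does not depend on the metric. For a $J$-holomorphic map $f$, the derivative $f_\zeta$ is a holomorphic section of $f^*T^{1,0}$. Consequently, as in \cite{Ko},
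\begin{equation}\label{curv}
\partial_\zeta\partial_{\bar\zeta}\log|f_\zeta|^2\geq-H(f_\zeta)\,|f_\zeta|^2 ,
\end{equation}
where $H$ is the holomorphic sectional curvature of $\nabla$. For nonconstant $f$ this holds in the sense of distributions, since the zeros of $f_\zeta$ contribute positive masses.

The line bundle $T^{1,0}S$ is a holomorphic subbundle of $T^{1,0}|_S$. Fix a smooth complex complement, and let $\beta$ be the off-diagonal part of $\bar\partial$ in this splitting. It is a $(0,1)$-form with values in the maps from the complement to $T^{1,0}S$.

Choose the metric along $S$ so that the splitting is orthogonal, $S$ has its Poincar\'e metric, and the complement has $t$ times a fixed metric. By the Gauss equation, the value of $H$ on $TS$ is the curvature of $S$ plus a term proportional to $|\beta|^2=O(1/t)$. It is therefore negative for large $t$. Fix such a $t$ and extend the metric to the closed ball. By Step~1 and compactness, there are $c,C>0$ such that
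\begin{equation}\label{neg}
-H(x)|x|^2\geq c|x|^2-C\,\omega_0(x,Jx)\qquad\text{for all }x\neq0 .
\end{equation}

\smallskip
\noindent{\bf Step 3. Hyperbolicity.} Suppose that the ball contains an entire curve. By Brody's lemma \cite{KO} it contains one, $f$, with bounded derivative and $f_\zeta(0)\neq0$. Let $\mathcal A(r)$ and $L(r)$ be the area and the boundary length of $f|_{\{|\zeta|\leq r\}}$, and set
$$
\mathcal T(r)=\int_1^r\mathcal A(\rho)\frac{d\rho}\rho,\qquad
\mathcal L(r)=\int_1^rL(\rho)\frac{d\rho}\rho .
$$
Since $\omega_0$ is exact, the integral of $f^*\omega_0$ over $\{|\zeta|\leq r\}$ is $O(L(r))$. The function $\log|f_\zeta|^2$ is bounded above. So Jensen's formula, \eqref{curv} and \eqref{neg} give
\begin{equation}\label{jensen}
\mathcal T(r)\leq C'\mathcal L(r)+C'
\end{equation}
for some constant $C'$. On the other hand $L(\rho)^2\leq2\pi\rho\,\mathcal A'(\rho)$, and the Cauchy--Schwarz inequality yields
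$$
\mathcal L(r)^2\leq2\pi\,\mathcal T(r)\log\frac{\mathcal A(r)}{\mathcal A(1)} .
$$
We have $\mathcal T(r)\to\infty$, and the logarithm is $o(\mathcal T(r))$. This is clear if $\mathcal A$ is bounded. Otherwise $\mathcal T(r)/\log r\to\infty$, while $\mathcal A(r)=O(r^2)$. Hence $\mathcal L=o(\mathcal T)$, which contradicts \eqref{jensen}.
\end{proof}

Two questions remain outside the reach of this method. We do not know whether the boundary of every hyperbolic domain is symplectically fillable. And since our spheres come from the boundary, we obtain no restriction on closed manifolds. In particular, we do not decide whether $S^6$ carries a hyperbolic almost complex structure.

\begin{thebibliography}{99}

\bibitem{AS} M.~Abouzaid, P.~Seidel, An open string analogue of Viterbo functoriality, Geom. Topol. 14 (2010).

\bibitem{Au} M.~Audin, Symplectic and almost complex manifolds, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994.

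\bibitem{Ba} V.~Bangert, Existence of a complex line in tame almost complex tori, Duke Math. J. 94 (1998).

\bibitem{BGZ} K.~Barth, H.~Geiges, K.~Zehmisch, The diffeomorphism type of symplectic fillings, J. Symplectic Geom. 17 (2019).

\bibitem{BEM} M.~S.~Borman, Y.~Eliashberg, E.~Murphy, Existence and classification of overtwisted contact structures in all dimensions, Acta Math. 215 (2015).

\bibitem{Ca} S.~Cattalani, Ahlfors currents and symplectic non-hyperbolicity, arXiv:2504.10790.

\bibitem{CE} K.~Cieliebak, Y.~Eliashberg, From Stein to Weinstein and back, AMS Colloq. Publ. 59, 2012.

\bibitem{Du} J.~Duval, Sur le lemme de Brody, Invent. Math. 173 (2008).

\bibitem{El89} Y.~Eliashberg, Classification of overtwisted contact structures on 3-manifolds, Invent. Math. 98 (1989).

\bibitem{El90} Y.~Eliashberg, Filling by holomorphic discs and its applications, in: Geometry of low-dimensional manifolds 2, London Math. Soc. Lecture Note Ser. 151, 1990.

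\bibitem{El92} Y.~Eliashberg, Contact 3-manifolds twenty years since J.~Martinet's work, Ann. Inst. Fourier 42 (1992).

\bibitem{EM} Y.~Eliashberg, E.~Murphy, Making cobordisms symplectic, J. Amer. Math. Soc. 36 (2023); arXiv:1504.06312.

\bibitem{Gr85} M.~Gromov, Pseudo holomorphic curves in symplectic manifolds, Invent. Math. 82 (1985).

\bibitem{HLS} H.~Hofer, V.~Lizan, J.-C.~Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, J. Geom. Anal. 7 (1997).

\bibitem{Hu} C.~Hummel, Gromov's compactness theorem for pseudo-holomorphic curves, Progr. Math. 151, Birkh\"auser, 1997.

\bibitem{IR} S.~Ivashkovich, J.-P.~Rosay, Schwarz-type lemmas for solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost complex manifolds, Ann. Inst. Fourier 54 (2004).

\bibitem{Ko} S.~Kobayashi, Almost complex manifolds and hyperbolicity, Results Math. 40 (2001).

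\bibitem{KO} B.~Kruglikov, M.~Overholt, Pseudoholomorphic mappings and Kobayashi hyperbolicity, Differential Geom. Appl. 11 (1999).

\bibitem{LYY} Q.~Liu, Y.~Yang, Z.~You, Brody hyperbolicity and genus-zero isoperimetric inequalities, arXiv:2612.15120.

\bibitem{Mc90} D.~McDuff, The structure of rational and ruled symplectic 4-manifolds, J. Amer. Math. Soc. 3 (1990).

\bibitem{Mc91} D.~McDuff, Symplectic manifolds with contact type boundaries, Invent. Math. 103 (1991).

\bibitem{MS} D.~McDuff, D.~Salamon, $J$-holomorphic curves and symplectic topology, 2nd ed., AMS Colloq. Publ. 52, 2012.

\bibitem{Ni} K.~Niederkr\"uger, The plastikstufe -- a generalization of the overtwisted disk to higher dimensions, Algebr. Geom. Topol. 6 (2006).

\bibitem{OV} A.~Oancea, C.~Viterbo, On the topology of fillings of contact manifolds and applications, Comment. Math. Helv. 87 (2012).

\bibitem{SSZ} W.~Schmaltz, S.~Suhr, K.~Zehmisch, Non-fillability of overtwisted contact manifolds via polyfolds, arXiv:2011.02249.

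\end{thebibliography}

\end{document}
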